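# The sharp threshold for simple connectivity of random 2-complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Luria and Peled that the Linial–Meshulam random 2-complex has a sharp threshold for simple connectivity at $p=(\gamma n)^{-1/2}$, where $\gamma=256/27$. Below the threshold, the fundamental group has an infinite torsion-free hyperbolic quotient. The same proof shows that the thresholds for simple connectivity of the random clique complex, and for the existence of a weakly $K_3$-saturated spanning tree in the random graph, have order exactly $n^{-1/3}$.

## 1. Introduction

Let $X(n,q,p)$ be obtained from the random graph $G(n,q)$ by filling each 3-cycle with a triangle, independently with probability $p$. Then $Y(n,p)=X(n,1,p)$ is the Linial–Meshulam complex, and $X(n,q,1)$ is the 2-skeleton of the random clique complex. Throughout, $\gamma=256/27$, and "a.a.s." means with probability tending to 1.

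### Previous results

Babson, Hoffman and Kahle [BHK] proved that $\pi_1(Y(n,p))$ is a.a.s. nontrivial and hyperbolic when $p\le n^{-1/2-\theta}$, for fixed $\theta>0$. They also proved that it is a.a.s. trivial when $p\ge C\sqrt{\log n/n}$.

The upper bound was improved to $O(n^{-1/2})$ by Gundert and Wagner [GW], to $\frac12n^{-1/2}$ by Korándi, Peled and Sudakov [KPS], and to $(\gamma n)^{-1/2}$ by Luria and Peled [LP]. Luria and Peled conjectured that their bound is sharp. To my knowledge the best lower bound has remained $n^{-1/2-o(1)}$, so even the order of the threshold was unknown.

For clique complexes, the lower bound $n^{-1/3-o(1)}$ is due to Babson [Ba] and to Costa, Farber and Horak [CFH]. In the general model, Costa and Farber [CF] proved nontriviality when $nq\to\infty$ and $n^{1+\theta}q^3p^2\to0$.

### New results

**Theorem 1.** *Fix $c>0$. The complex $Y(n,c/\sqrt n)$ is a.a.s. simply connected if $c>\gamma^{-1/2}$, and a.a.s. not simply connected if $c<\gamma^{-1/2}$.*

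The first assertion is [LP, Theorem 1.1]. The second is new, and follows from the case $q=\delta=1$, $\ell=3$ of our main result.

**Theorem 2.** *Fix $\delta>0$ and an integer $\ell\ge3$ with $\ell\delta>2$. Put $\varepsilon=(\log\log n)^5/\log n$, and suppose that*
$$nq\ge n^{\delta},\qquad \gamma nq^3p^2\le1-\varepsilon .$$
*Then a.a.s. $X=X(n,q,p)$ is connected, and $\pi_1(X)$ has an infinite torsion-free hyperbolic quotient in which all but an $o(1)$ fraction of the $\ell$-cycles of $X$ are nontrivial.*

A spanning tree *activates* a graph if the remaining edges can be added one at a time, each completing a 3-cycle. Korándi and Sudakov [KS] asked when $G(n,q)$ has such a tree. Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii [CPSTZ] proved that an activating tree forces the clique complex to be simply connected. They showed that a.a.s. such a tree exists for $q\ge(1+\theta)n^{-1/3}$, and none exists for $q<n^{-1/3-\theta}$. They obtained a lower bound of the right order, $(2^{-7/3}-\theta)n^{-1/3}$, for trees of diameter at most $n^{1/18-\theta}$. Theorem 2 with $p=1$ removes the restriction on the diameter and improves the constant.

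**Corollary 3.** *Fix $c<\gamma^{-1/3}=0.472\ldots$. If $n^{-1/2}\le q\le cn^{-1/3}$, then a.a.s. the clique complex of $G(n,q)$ is not simply connected and no spanning tree activates $G(n,q)$. Hence both thresholds are $\Theta(n^{-1/3})$.*

We do not claim that the constant in Corollary 3 is sharp, or that $\pi_1(X)$ itself is hyperbolic.

### Method

We follow the subcritical strategy of Gravner and Kolesnik [GK] for transitive closure in a polluted environment. They measure a derivation by the number of *distinct* vertices it needs. This quantity is subadditive, so a large witness forces witnesses at all smaller scales, as in Aizenman and Lebowitz [AL]. A first moment estimate then excludes one logarithmic scale. In their oriented model, witnesses are counted by Catalan numbers.

Here a derivation is a van Kampen diagram, and we measure it by its number of distinct relators. Tutte's numbers replace the Catalan numbers. The approach of [BHK] instead measures area and applies Gromov's local-to-global principle [Gr], so it must control how often each face is repeated. Counting distinct relators avoids that difficulty.

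Several other ideas are borrowed. A local-to-global argument that counts distinct vertices appears in [CPSTZ], for activation from shallow trees. Our planar decomposition uses the tree–cotree idea of Lipton and Tarjan [LT], and nets are used to find short curves in planar graphs in [BP]. Discarding redundant faces while tracking Euler characteristics goes back to [BHK, CF].

Sections 2 and 3 are deterministic. Section 4 counts witnesses, and Section 5 proves Theorem 2.

## 2. An Aizenman–Lebowitz principle for presentations

A *diagram* over a finite presentation $G=\langle S\mid R\rangle$ is a finite connected plane multigraph with oriented edges labelled by generators. Each bounded face, called a *cell*, reads a relator up to cyclic shift and inversion. The outer face reads the *boundary word*, whose length is the *perimeter*. In a *spherical* diagram every face is a cell. A diagram is *reduced* if no two cells are mirror images across a common edge.

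We use three standard facts.

- Every nonempty cyclically reduced word that is trivial in $G$ bounds a reduced diagram [LS, Chapter V].
- A linear isoperimetric inequality implies hyperbolicity. A retract of a hyperbolic group is undistorted, and hence hyperbolic [BH].
- If there is no reduced spherical diagram, then the presentation complex is aspherical [Ge], and so $G$ is torsion-free.

For $Q\subseteq R$, call a generator *free in $Q$* if it occurs, with either sign, in exactly one member of $Q$. Let $\beta(Q)$ be the number of such generators.

**Proposition 4.** *Let $\Lambda$ be a sufficiently large integer and let $k=\Lambda^5$. Suppose that every relator has length 1, 2 or 3 and involves no generator twice. Suppose also that*
$$|Q|\le\Lambda\,\beta(Q)\quad\text{for all }Q\subseteq R\text{ with }|Q|\le k. \tag{1}$$
*Then the following hold.*

*(a) If $Q$ is the set of relators used in a reduced diagram of perimeter between 1 and $\Lambda$, then $|Q|<k$, and every generator free in $Q$ occurs in the boundary word.*

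*(b) $G$ is torsion-free and hyperbolic.*

**Proof.** Put
$$r=\lceil3\Lambda\log k\rceil+1,\qquad h=4r+1,\qquad M=\Lambda(2\Lambda+1)h.$$
Since $M=O(\Lambda^3\log\Lambda)$, we may assume that $\Lambda M<k$ and $\Lambda\ge7$.

Let $D$ be a reduced diagram of any perimeter $m\ge1$, with outer face $o$. For a set $U$ of cells, let $L(U)$ be the set of their relators. Let $\partial U$ be the set of edges with exactly one side in $U$.

*Step 1: sets of cells using few relators.* No edge has the same relator on both sides. Indeed, a generator occurs at most once in a relator, so the two cells would be distinct and mirror images of each other.

Consequently, every generator free in $L(U)$ labels an edge of $\partial U$. This proves the last assertion of (a). Together with (1), it gives
$$|L(U)|\le k\ \Longrightarrow\ |L(U)|\le\Lambda|\partial U|. \tag{2}$$
We also claim that, with distances measured in the dual graph of $D$,
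$$|L(U)|\le k\ \Longrightarrow\ \text{every cell of $U$ is within distance $r$ of a face outside $U$.} \tag{3}$$

Let $Q_0=L(U)$. Obtain $Q_{i+1}$ from $Q_i$ by deleting every relator that contains a generator free in $Q_i$. By (1), $|Q_{i+1}|\le(1-\frac1{3\Lambda})|Q_i|$, so $Q_r=\emptyset$.

A cell of $U$ with relator in $Q_i\setminus Q_{i+1}$ has an edge whose label is free in $Q_i$. The face across that edge either lies outside $U$ or has its relator in $Q_0\setminus Q_i$. By induction on $i$, the cell is within distance $i+1$ of a face outside $U$. This proves (3).

*Step 2: a shallow forest.* Let $B$ be the set of vertices on $o$, so $1\le|B|\le m$. Let $A$ be a maximal set of vertices at distance more than $2r$ from each other and from $B$. Take a breadth-first spanning forest $F$ of $D$ with root set $A\cup B$. It joins each vertex to a nearest root by a path of length at most $2r$. The tree $F_a$ rooted at $a\in A$ contains every vertex within distance $r$ of $a$.

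Let $H$ be the plane dual of the contraction $D/F$. Its vertices are the faces of $D$, and its edges correspond to the edges outside $F$. It is connected, and by Euler's formula its cycle rank is $|A|+|B|-1$. In $H$, cells have degree at most 3 and $o$ has degree at most $m$.

If exactly $j$ edges of $H$ leave a set $U$ of cells, then
$$|\partial U|\le jh. \tag{4}$$
To see this, extend each of the $j$ edges of $\partial U\setminus F$ by the forest paths from its ends to their roots. This gives $j$ walks of length at most $h$. All degrees in $\partial U$ are even. So the mod 2 sum of $\partial U$ and these walks is a subgraph of $F$ in which only roots can have odd degree. Each tree has only one root, so this subgraph has no edges, and (4) follows.

*Step 3: the Aizenman–Lebowitz step.* Let $T$ be a subtree of $H-o$. Its *loose edges* are the edges of $H$ that meet $T$ but do not belong to it. We claim that
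$$T\text{ has at most $2\Lambda$ loose edges}\ \Longrightarrow\ |L(V(T))|\le M. \tag{5}$$

Root $T$, and let $U_u$ consist of a vertex $u$ and its descendants. At most $2\Lambda+1$ edges of $H$ leave $U_u$. Suppose that $|L(U_{u'})|\le M$ for every child $u'$ of $u$. Then $|L(U_u)|\le1+3M\le k$, and (2) and (4) improve this to $|L(U_u)|\le M$. Induction from the leaves proves (5).

*Step 4: $|A|\le|B|$.* Obtain $H'$ from $H$ by repeatedly deleting vertices of degree 1 other than $o$. Then $H$ consists of $H'$ with trees hanging from it, and the two graphs have the same cycle rank.

Each cell in $H'$ has degree 2 or 3 there. Call it a *branch cell* if this degree is 3, and let $t$ be the number of branch cells. Then
$$t-2\le\sum_{u\in V(H')}(\deg_{H'}u-2)=2(|A|+|B|-2). \tag{6}$$

For $a\in A$, let $C_a$ be the set of faces of $D$ with a vertex in $F_a$. They are all cells, since $F_a$ avoids $B$. They are the faces around the vertex $a$ of $D/F$, so they form the vertex set of a face boundary of $H$. That boundary is connected, and it contains a cycle because $H$ has at least two faces. Hence $W_a=C_a\cap V(H')$ is nonempty and induces a connected subgraph of $H'$. Let $U$ consist of $W_a$ and the trees hanging from it. Then $C_a\subseteq U$ and $o\notin U$.

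Suppose that $W_a$ contains at most 11 branch cells. A spanning tree of $H[U]$ then has at most
$$(2|W_a|+11)-2(|W_a|-1)=13$$
loose edges. So $|L(U)|\le k$ by (5).

Take a cell containing $a$. Any two distinct vertices of a cell are adjacent. By induction on $i\le r$, each face at dual distance $i$ from the chosen cell has a vertex within distance $i$ of $a$, and is therefore a cell in $C_a\subseteq U$. This contradicts (3).

So each $W_a$ contains at least 12 branch cells. A cell has at most three vertices, and hence lies in at most three of the sets $W_a$. By (6), $12|A|\le3t\le6(|A|+|B|)$, which gives $|A|\le|B|$.

*Step 5: conclusion.* Fix a spanning tree $T$ of $H$. By Step 4, at most $2m-1$ edges of $H$ lie outside $T$.

The forest $T-o$ has at most $m$ components, each with at most $2m$ loose edges. If $m\le\Lambda$, then (5) shows that $D$ uses at most $mM<k$ relators. This proves (a).

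For general $m$, mark $o$ and the ends of the edges outside $T$. Then also mark the vertices that have degree at least 3 in the smallest subtree of $T$ containing these marks. At most $8m$ vertices are marked in total. Deleting them from $T$ leaves at most $25m$ subtrees, each with at most two loose edges. By (5), (4) and (3), each subtree has at most $2h\cdot3^r$ cells. Thus $D$ has at most $(8+50h3^r)m$ cells, and $G$ is hyperbolic.

Finally, suppose that a reduced spherical diagram exists. Regard one of its cells as the outer face. By (a), the set $Q$ of all its relators has $1\le|Q|\le k$. Every edge has different relators on its two sides, so $\beta(Q)=0$. This contradicts (1). Hence $G$ is torsion-free. ∎

## 3. From complexes to presentations

Random complexes near the threshold contain many small spheres and projective planes, which violate (1). We now remove all such obstructions at the cost of passing to a quotient.

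Let $Z$ be a set of triangles, with edge set $E(Z)$ and vertex set $V(Z)$. Put
$$\chi(Z)=|V(Z)|-|E(Z)|+|Z|.$$
The *degree* of an edge is the number of triangles of $Z$ containing it. An edge of degree 1 is *free*, and $b(Z)$ denotes the number of free edges.

A nonempty set $Z$ is *strongly connected* if any two of its triangles are joined by a chain in $Z$ in which consecutive triangles share an edge. The *components* of $Z$ are its maximal strongly connected subsets. They are pairwise edge-disjoint.

Given an integer $\lambda$, put $K=\lambda^7$. A **witness** is a strongly connected set $Z$ with $|Z|\le K$ and $\chi(Z)\le1$.

**Proposition 5.** *Let $\lambda$ be a sufficiently large integer. Let $X$ be a finite connected simplicial 2-complex in which every witness satisfies*
$$|Z|\le\lambda\,(b(Z)+1). \tag{7}$$
*Then $\pi_1(X)$ has a torsion-free hyperbolic quotient $\Gamma$ with the following property. If a cycle $\sigma$ of length at most $\lambda$ is trivial in $\Gamma$, then some witness $Z$ in $X$ shares at least $\max\{1,b(Z)\}$ edges with $\sigma$.*

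**Proof.** Put $\Lambda=2\lambda$ and $k=\Lambda^5$. For large $\lambda$ we have $k(1+3\lambda)\le K$.

Let $z(Z)$ be the cycle rank of the graph $E(Z)$, and put $\psi(Z)=|Z|-z(Z)$. Three properties follow directly from the definition.

- If $Z$ is strongly connected, then $\psi(Z)=\chi(Z)-1$.
- If $Z_1$ and $Z_2$ are edge-disjoint, then $\psi(Z_1\cup Z_2)\le\psi(Z_1)+\psi(Z_2)$.
- Adding a triangle that has an edge outside $E(Z)$ does not increase $\psi$, since its boundary is a new independent cycle.

We maintain two disjoint sets $R$ and $N$ of triangles of $X$. Edges in $E(N)$ are *dead*, and all other edges are *live*. Let $G(R,N)$ be the group generated by symbols $x_{uv}=x_{vu}^{-1}$, for the edges $uv$ of $X$, with relations
$$x_{uv}=1\quad(uv\text{ dead}),\qquad x_{uv}x_{vw}x_{wu}=1\quad(uvw\in R).$$
Every walk in $X$ has a value in this group. For $Q\subseteq R$, let $\beta(Q)$ be the number of live free edges of $Q$.

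We maintain two invariants.

- **(I1)** $N$ has no free edges, and each component $P$ of $N$ has $\psi(P)\le0$ and $|P|\le\lambda$.
- **(I2)** The boundary of every triangle of $X$ has value 1 in $G(R,N)$.

Initially $N=\emptyset$ and $R$ contains all the triangles of $X$.

*The reduction step.* Suppose that some nonempty $Q\subseteq R$ has $|Q|\le k$ and $\beta(Q)=0$. Choose such a $Q$ minimal under inclusion. It is then strongly connected. Let $P$ be the union of the components of $N$ that share an edge with $Q$. By (I1), $\psi(P)\le0$. The set $P\cup Q$ is strongly connected, has no free edges, and has at most $k+3k\lambda\le K$ triangles.

*Case 1: $\psi(P\cup Q)\le0$.* Move $Q$ from $R$ to $N$. The new component $P\cup Q$ is a witness, so it has at most $\lambda$ triangles by (7). The new group is a quotient of the old one. Both invariants persist.

*Case 2: $\psi(P\cup Q)\ge1$.* Delete any one triangle $t\in Q$ from $R$. We show that $\partial t$ has value 1 in $G(R\setminus\{t\},N)$, so that the group is unchanged and both invariants persist.

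By minimality, every nonempty subset of $Q\setminus\{t\}$ has a live free edge. We can therefore list $Q\setminus\{t\}$ as $t_1,\dots,t_j$ so that each $t_i$ has a live edge $e_i$ lying in none of $t_1,\dots,t_{i-1}$. The inequalities for $\psi$ give
$$z(P\cup Q)\le|P|+j\le z(P)+j.$$

Delete $e_j,\dots,e_1$ from the graph $E(P\cup Q)$, in that order. When $e_i$ is deleted, the other two edges of $t_i$ are still present. So the cycle rank drops by one, and any closed walk can be rerouted along these two edges without changing its value.

The final graph contains $E(P)$ and has cycle rank at most $z(P)$. All its cycles therefore lie in $E(P)$ and consist of dead edges. Thus every closed walk in it has value 1, including the rerouted $\partial t$.

*The final presentation.* Each step decreases $|R|$, so the process stops. At that point,
$$\beta(Q)\ge1\quad\text{for all nonempty }Q\subseteq R\text{ with }|Q|\le k. \tag{8}$$
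For such a $Q$, let $\widehat Q$ be its union with all components of $N$ that share an edge with it. Then $|\widehat Q|\le K$, and the free edges of $\widehat Q$ are exactly the live free edges of $Q$.

A component $Z$ of $\widehat Q$ consists of a nonempty subset of $Q$ and some components of $N$. By (8), $b(Z)\ge1$. Also by (8), $Z$ can be built from those components of $N$ by adding triangles that each bring a new edge. Hence $\psi(Z)\le0$, and $Z$ is a witness. Now (7) gives $|Z|\le2\lambda b(Z)$. Summing over the components gives $|Q|\le\Lambda\beta(Q)$.

Erase the dead generators from the presentation of $G=G(R,N)$. By (8), no relator from $R$ becomes empty. Proposition 4 now applies, so $G$ is torsion-free and hyperbolic.

*The quotient.* By (I2), evaluating closed walks defines a homomorphism $\pi_1(X)\to G$. Let $\Gamma$ be its image.

Choose a spanning tree of $X$ that contains a maximal forest of dead edges. Let $g_u$ be the value of the tree path from the base point to $u$. Then $g_u=g_v$ whenever $uv$ is dead. So the assignment $x_{uv}\mapsto g_ux_{uv}g_v^{-1}$ respects all the relations. Its image lies in $\Gamma$, and it fixes $\Gamma$ pointwise. Thus $\Gamma$ is a retract of $G$, and is torsion-free and hyperbolic.

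Finally, let $\sigma$ be a cycle of length at most $\lambda$ that is trivial in $\Gamma$. If $\sigma$ has a dead edge, the component of $N$ containing that edge is the required witness.

Otherwise the word of $\sigma$ is nonempty and cyclically reduced, so it bounds a reduced diagram. By Proposition 4(a), the set $Q$ of triangles used has $1\le|Q|<k$, and all its live free edges lie on $\sigma$. Any component $Z$ of $\widehat Q$ is then a witness with $b(Z)\ge1$ whose free edges all lie on $\sigma$. ∎

## 4. Counting witnesses

For a set $Z$ of $f$ triangles, let $s=\sum_{a\in E(Z)}\max\{\deg a-2,0\}$. Write $b=b(Z)$, $\chi=\chi(Z)$, $e=|E(Z)|$ and $v=|V(Z)|$. Counting incidences between edges and triangles gives
$$e=\frac{3f+b-s}2,\qquad v=\chi+\frac{f+b-s}2. \tag{9}$$

We use two published results.

**Tutte's formula** [Tu]. The number of rooted triangulations of the sphere with $j+3$ vertices, without loops or multiple edges, is
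$$\tau_j=\frac{2\,(4j+1)!}{(j+1)!\,(3j+2)!}.$$
Since $\binom{4j}j\le\gamma^j$, we have $\tau_j\le2\gamma^j/(j+1)^2$. Hence $\sum_j\tau_j\gamma^{-j-3}<1$. By induction on $\nu$, there are at most $\gamma^\nu$ ordered lists of such triangulations with $\nu$ vertices in total.

**Separators** [DMW]. A graph with $u$ vertices and Euler genus at most $g$ has treewidth at most $2\sqrt{(2g+3)u}-1$. It therefore has a set of at most $2\sqrt{(2g+3)u}$ vertices whose removal leaves components with at most $u/2$ vertices each.

**Lemma 6.** *There is an absolute constant $C$ such that the following holds. Let $\chi\le1$ and put $\xi=b+s+2-\chi$. The number of strongly connected sets of triangles on $[n]$ with parameters $(f,b,s,\chi)$ is at most*
$$n^v\,\gamma^{f/2}\exp\!\big(C\sqrt{\xi f}\,\log^2(2f)\big).$$

**Proof.** Let $Z$ be such a set. We have $1\le\xi\le7f$, because $b+s\le3f$ and $\chi\ge-2f$. Put $\Delta=\sqrt{\xi f}\log(2f)$, so that $\xi=O(\Delta)$. We encode $Z$ by a list of labelled spheres.

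*Step 1: a surface.* Let $J$ be a set of edges of degree 2. Take disjoint copies of the triangles of $Z$ and glue them along the edges in $J$. The result $\Sigma(J)$ is a compact surface, possibly disconnected or nonorientable. Its vertices inherit labels from $[n]$.

Suppose that $\Sigma(J)$ has $m$ boundary edges. Then it has at most $m+1$ components, since by strong connectivity a component without boundary contains all of $Z$.

Let $g(J)$ be the sum of the Euler genera of the components, after capping their boundary circles. Shrinking $J$ cuts the surface, and so does not increase $g(J)$.

Start with the set $J_0$ of all edges of degree 2. The surface $\Sigma(J_0)$ has $m_0\le b+3s$ boundary edges. It has at least $v$ vertices and at most $e+m_0$ edges, so its Euler characteristic is at least $\chi-m_0$. Hence
$$g(J_0)\le2(m_0+1)-(\chi-m_0)\le9\xi.$$

*Step 2: cutting to genus zero.* Proceed in rounds. In each round, consider every component with Euler genus $g_i\ge1$, and let $f_i$ be its number of triangles. Its dual graph has maximum degree at most 3 and Euler genus at most $g_i$. Take a separator of this graph, and unglue all sides of the triangles in the separator.

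By Cauchy–Schwarz, one round removes
$$O\Big(\sum_i\sqrt{g_if_i}\Big)=O(\sqrt{\xi f})$$
edges from $J$. Each round reduces the largest size of a component of positive genus by at least half. After $O(\log 2f)$ rounds, every component has genus zero. The surface then has $m=O(\Delta)$ boundary edges and $\kappa\le m+1$ components.

*Step 3: closing up to spheres.* The surface has no loops, because the ends of an edge have different labels. Parallel edges must be copies of the same edge of $Z$. An edge in $J$ has only one copy, so parallel edges occur only on the boundary.

Subdivide each of the $m$ boundary edges in turn. If the edge $xy$ currently lies in the triangle $xyw$, insert a vertex $x'$ with the same label as $x$, and replace $xyw$ by $xx'w$ and $x'yw$. After all the subdivisions, the graph is simple. Now cone off each boundary circle with a new vertex labelled $*$.

We obtain $\kappa$ triangulated spheres without loops or multiple edges, with $f+3m$ triangles in total. They determine $Z$: its members are exactly the label sets of the triangles that carry three distinct labels from $[n]$.

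By Euler's formula, the total number of vertices is
$$\nu=\frac{f+3m}2+2\kappa=\frac f2+O(\Delta).$$
Also $v\le\nu\le7f$, since $m\le3f$ and $\kappa\le f$. By (9), $f/2-v\le\xi$, and so $\nu-v=O(\Delta)$.

*Step 4: counting.* For each $\nu$ there are at most $\gamma^\nu$ lists of spheres. To label a list using exactly $v$ elements of $[n]$, first choose one representative vertex for each of these labels, and then label the other vertices. This gives at most
$$\binom\nu v\,n^v\,(v+1)^{\nu-v}\le n^v(7f+1)^{2(\nu-v)}$$
labellings. Summing over the at most $7f$ possible values of $\nu$ gives $n^v\gamma^{f/2}\exp(O(\Delta\log2f))$, as required. ∎

## 5. Proof of Theorem 2

Take $\lambda=\lceil\log^2n\rceil$ and $K=\lambda^7$, and let $n$ be large. A given set of triangles is present in $X$ with probability $q^ep^f$. By (9),
$$n^v\gamma^{f/2}q^ep^f=(\gamma nq^3p^2)^{f/2}\,n^\chi(nq)^{(b-s)/2}\le \exp(-\varepsilon f/2)\,n^\chi(nq)^{(b-s)/2}.$$
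For $f\le K$, the AM–GM inequality gives
$$C\sqrt{\xi f}\log^2(2f)\le\frac{\varepsilon f}4+\eta\,\xi\log n,
\qquad\text{where}\quad
\eta=\frac{C^2\log^4(2K)}{\varepsilon\log n}=O\Big(\frac1{\log\log n}\Big).$$

Let $W(f,b)$ be the expected number of witnesses in $X$ with $f$ triangles and $b$ free edges. Write $\chi=1-i$, so that $\xi=b+1+s+i$. Lemma 6 and the assumption $nq\ge n^\delta$ give
$$
\begin{aligned}
W(f,b)&\le \exp(-\varepsilon f/4)\,n^{1+\eta(b+1)}(nq)^{b/2}
\sum_{s\ge0}\Big(\frac{n^\eta}{\sqrt{nq}}\Big)^s\sum_{i\ge0}n^{(\eta-1)i}\\
&\le2\exp(-\varepsilon f/4)\,n^{1+\eta(b+1)}(nq)^{b/2}.
\end{aligned}\tag{10}
$$

**Proposition 5 applies.** Suppose that $f>\lambda(b+1)$. Since $\varepsilon\lambda/\log n\to\infty$, we have $\exp(-\varepsilon f/4)\le n^{-3(b+1)}$. So (10) gives $W(f,b)\le2/n$. There are $O(K^2)=o(n)$ possible pairs $(f,b)$. Hence a.a.s. every witness in $X$ satisfies (7).

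The complex is also a.a.s. connected, since $nq\ge n^\delta$. Let $\Gamma$ be the torsion-free hyperbolic quotient given by Proposition 5.

**Most $\ell$-cycles survive.** Call an $\ell$-cycle of $X$ *bad* if it shares at least $\max\{1,b(Z)\}$ edges with some witness $Z$ in $X$. Every $\ell$-cycle that is trivial in $\Gamma$ is bad.

Fix $1\le j\le\ell$. By (10), the expected number of witnesses with at most $j$ free edges is at most $n^{1+o(1)}(nq)^{j/2}$. Condition on the presence of one such witness $Z$, and consider the $\ell$-cycles that share exactly $j$ edges with it. Note that $|V(Z)|\le3K=n^{o(1)}$.

- If $j<\ell$, such a cycle has at least $j+1$ vertices in $V(Z)$ and needs $\ell-j$ further edges. The conditional expected number of these cycles is at most $n^{\ell-j-1+o(1)}q^{\ell-j}$.
- If $j=\ell$, there are at most $(3K)^\ell=n^{o(1)}$ such cycles.

Summing over $j$, the expected number of bad cycles is at most
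$$n^{o(1)}(nq)^\ell\Big((nq)^{-1/2}+n\,(nq)^{-\ell/2}\Big).$$
This is $o((nq)^\ell)$, because $nq\ge n^\delta$ and $\ell\delta>2$.

Since $nq\to\infty$, the standard second moment estimate shows that $G(n,q)$ a.a.s. has $(1+o(1))(nq)^\ell/(2\ell)$ cycles of length $\ell$. By Markov's inequality, a.a.s. only an $o(1)$ fraction of them are bad. All the others are nontrivial in $\Gamma$. In particular $\Gamma$ is nontrivial, and since it is torsion-free, it is infinite. ∎
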